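\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\step}[1]{\smallskip\noindent\textbf{\textit{Step #1.}}}
\newcommand{\R}{\mathbb R}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sX}{\mathsf X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\DD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\init}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\n}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
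\DeclareMathOperator{\Op}{Op}

\title[From Schr\"odinger to Vlasov--Poisson and Landau]{From the $N$-body Schr\"odinger equation with Coulomb interaction to the Vlasov--Poisson equation and its Landau correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ quantum particles in $\R^3$ with the exact Coulomb or gravitational interaction, starting from a smooth factorized mixed state, as $N\to\infty$ and $\hbar\to0$. No cutoff, noise or exclusion principle is used. If $N\hbar^2\geq C\log(1/\hbar)$, then on any fixed time interval the marginals stay within $O(\sqrt{\log(1/\hbar)/N})$ of the Hartree dynamics and within $O(\hbar)$ of the Vlasov--Poisson dynamics, in trace norm. If $N\hbar^2\geq\log^3(1/\hbar)$, we also identify the first correction to the mean-field equation. It is Landau's collision operator with the coefficient $2\pi\log(1/\hbar)/N$. This holds for short times, and on any time interval on which the characteristics do not refocus completely.
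\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kinetic theory describes a plasma or a self-gravitating gas by the Vlasov--Poisson equation at leading order, and by Landau's collision term at the next order. The coefficient of this term contains the Coulomb logarithm, which is usually obtained by cutting off a divergent integral by hand.

We derive both orders from the $N$-body Schr\"odinger equation with the potential $\pm1/|x|$ in dimension three, in a joint mean-field and semiclassical limit.

\subsection{Context and state of the art}

\subsubsection{Vlasov--Poisson and Landau equations}
Let $K(x)=\pm1/|x|$. The Vlasov--Poisson equation for a probability density $f(t,x,\xi)$ on $\R^3\times\R^3$ is
\begin{equation}\label{eq:VP}
\partial_tf+\xi\cdot\nabla_xf-\nabla V_f\cdot\nabla_\xi f=0,\qquad V_f=K*\rho_f,\qquad\rho_f=\int f\dd\xi.
\end{equation}
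Smooth compactly supported data give global smooth solutions with compact support, see \cite{Pf} and \cite[Appendix~A]{LS}. With $f_*=f(t,x,\xi_*)$ and $\DD=\nabla_\xi-\nabla_{\xi_*}$, Landau's operator \cite{La} is
\begin{equation}\label{eq:Landau}
\cQ(f)=\nabla_\xi\cdot\int\mathsf a(\xi-\xi_*)\,\DD(ff_*)\dd\xi_*,\qquad
\mathsf a(\zeta)=\frac1{|\zeta|}\Big(\mathrm{Id}-\frac{\zeta\otimes\zeta}{|\zeta|^2}\Big).
\end{equation}

From classical particles, \eqref{eq:VP} has been derived with an $N$-dependent cutoff \cite{FP} and for monokinetic data \cite{Se}, and its Fokker--Planck variant has been derived from particles with noise \cite{FW}. The duality method of \cite{BDJ} treats square integrable forces. It was extended to the two-dimensional Coulomb force in \cite{DJ}, and to three-dimensional sub-Coulomb forces with vanishing noise in \cite{NN}. As pointed out in \cite{DJ}, the three-dimensional Coulomb force is critical for velocity averaging, because it just fails to lie in $H^{-1/2}_{\mathrm{loc}}$. Collision terms of Landau or Lenard--Balescu type have been obtained as first-order corrections for smooth potentials \cite{BPS,Du,DS}.

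\subsubsection{Schr\"odinger and Hartree equations}
Let $\opp=-i\hbar\nabla$ and $h=2\pi\hbar$. The density operator $\op_N$ of $N$ particles solves
\begin{equation}\label{eq:N}
i\hbar\,\partial_t\op_N=[H_N,\op_N],\qquad H_N=\sum_{j=1}^N\frac{|\opp_j|^2}2+\frac1{N-1}\sum_{i<j}K(x_i-x_j).
\end{equation}
Its marginal $\op_{N:\ell}$ is the partial trace over the last $N-\ell$ particles. The mean-field equation is the Hartree equation
\begin{equation}\label{eq:H}
i\hbar\,\partial_t\op=[H_{\op},\op],\qquad H_{\op}=\tfrac12|\opp|^2+V,\qquad V=K*\rho,\qquad\rho(x)=\op(x,x).
\end{equation}
For fixed $\hbar$, the limit from \eqref{eq:N} to \eqref{eq:H} is known for pure states \cite{EY,RS,KP} and for mixed states \cite{An,LW}. When $\hbar$ is restored, these quantitative estimates contain a factor like $e^{Ct/\hbar}$, so they need $N$ to be exponentially large in $1/\hbar$.

\subsubsection{Joint limit}
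For regular potentials, the joint limit goes back to \cite{NS,Sp}, and estimates uniform in $\hbar$ are proved in \cite{GMP,GPP}. For the Coulomb potential, Golse and Paul \cite{GP} treat monokinetic data. For fermions, Chong, Lafleche and Saffirio \cite{CLS} reach the potentials $|x|^{-a}$ with $a<1/2$ when $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$, and there are Coulomb results that are conditional \cite{PRSS} or use a cutoff \cite{CLL}.

Lafleche and Saffirio \cite{LS} proved that \eqref{eq:H} converges to \eqref{eq:VP} in trace norm at the rate $\hbar$. They listed as open problems the mean-field limit for mixed states with a singular potential, and the joint limit with a singular potential when $N$ and $\hbar$ are not tied together by the Pauli principle.

\subsubsection{Key novelties}
Theorem~\ref{thm:1} solves these two problems for the Coulomb potential and smooth factorized data, in the whole region $N\gtrsim\hbar^{-2}\log(1/\hbar)$. The factor $e^{Ct/\hbar}$ becomes $\sqrt{\log(1/\hbar)}$, and the rate $\hbar$ of \cite{LS} now holds between the $N$-body dynamics and \eqref{eq:VP}. Theorem~\ref{thm:2} identifies this logarithm with the Coulomb logarithm. To our knowledge, it is the first derivation of \eqref{eq:Landau} and of its logarithmic coefficient from an $N$-body Hamiltonian dynamics with the exact Coulomb potential.

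The main tool is a bound on the number of particles outside the mean-field state. Each such particle carries a weight that decreases along the transport flow. This gains half a derivative at the $N$-body level, and the criticality of the Coulomb force then costs only an additive logarithm in Gr\"onwall's inequality.

\subsubsection{Open problems}
\begin{itemize}
\item[i)] Our estimates do not cover $N\hbar^2\lesssim1$. A result uniform in $\hbar$ would contain the derivation of \eqref{eq:VP} from Newton's equations, which we do not obtain.
\item[ii)] We obtain the collision term on times of order one, where it is a small correction. The relaxation time $N/\log(1/\hbar)$ is not reached.
\end{itemize}

\subsubsection{Structure of the paper}
The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:strategy} sets up the method. Section~\ref{sec:one} contains the one-particle estimates. Sections~\ref{sec:p1} and~\ref{sec:p2} prove the two theorems. The appendices treat the propagation of regularity and some operator inequalities.

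\subsection{Main results}\label{sec:results}

\subsubsection{Operators and function spaces}
We write $\jb y=\sqrt{1+|y|^2}$ and
\[
L:=\log(1/\hbar).
\]
The Fourier transform is normalized by $F(x)=\int\widehat F(q)e^{iq\cdot x}\dd q$, so that $\widehat K(q)=\pm1/(2\pi^2|q|^2)$. Hilbert space norms and operator norms are denoted by $\n\cdot$. Scalar products are antilinear on the left, and $\jb B_\Psi=\jb{\Psi,B\Psi}$. An index on an operator indicates the particles on which it acts.

\subsubsection{Weyl quantization and initial data}
The Weyl quantization $\Op(\chi)$ has the kernel $h^{-3}\int\chi(\frac{x+y}2,\xi)e^{i(x-y)\cdot\xi/\hbar}\dd\xi$. We set $\op_f=h^3\Op(f)$. Fix a real function $g^\init\in C_c^\infty(\R^6)$ with $\n{g^\init}_{L^2}=1$. Throughout the paper, $f$, $\op$ and $\op_N$ solve \eqref{eq:VP}, \eqref{eq:H} and \eqref{eq:N} with the data
\begin{equation}\label{eq:data}
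f^\init=(g^\init)^2,\qquad\op^\init=h^3\Op(g^\init)^2,\qquad\op_N^\init=(\op^\init)^{\otimes N}.
\end{equation}
The operator $\op^\init$ is nonnegative and has trace one.

\subsubsection{Theorems}

\begin{thm}\label{thm:1}
Let $K=\pm1/|x|$ and $T>0$. There are positive constants $\hbar_0$, $C_*$ and $C$, depending only on $g^\init$ and $T$, such that if
\begin{equation}\label{eq:regime}
\hbar\leq\hbar_0\qquad\text{and}\qquad N\hbar^2\geq C_*L,
\end{equation}
then for all $t\in[0,T]$ and $1\leq\ell\leq N$
\begin{equation}\label{eq:thm1a}
\Tr\big|\op_{N:\ell}-\op^{\otimes\ell}\big|\leq C\sqrt{\frac{\ell L}N}.
\end{equation}
Moreover, with a constant that also depends on $\ell$,
\begin{equation}\label{eq:thm1b}
\Tr\big|\op_{N:\ell}-\op_f^{\otimes\ell}\big|\leq C_\ell\,\hbar.
\end{equation}
\end{thm}

The second result computes the amount by which $\op_{N:1}$ fails to solve the Hartree equation. For a real $\varphi\in C_c^\infty(\R^6)$ and $A=\Op(\varphi)$, this amount is
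\[
\mathcal D_N(t,\varphi):=\Tr\big(A(\op_{N:1}(t)-\op^\init)\big)-\int_0^t\Tr\Big(\frac i\hbar[H_{\op_{N:1}},A]\,\op_{N:1}\Big)\dd s.
\]
Given $T$, we set
\[
B_f:=\sup_{t\leq T}\int|q|^2|\widehat V_f(t,q)|\dd q,\qquad T_0:=(6B_f)^{-1/2}.
\]
Let $X(t,s,z)$ be the position at time $t$ of the characteristic of \eqref{eq:VP} that passes through $z=(x,\xi)$ at time $s$. We say that there is \emph{no complete refocusing} on $[0,T]$ if, for almost every $(s,z)$ with $s\in[0,T]$ and $z\in\operatorname{supp}f(s)$,
\begin{equation}\label{eq:NF}
\partial_\xi X(t,s,z)\text{ is not the zero matrix for any }t\in(s,T].
\end{equation}

\begin{thm}\label{thm:2}
Let $K=\pm1/|x|$, $T>0$ and let $\varphi\in C_c^\infty(\R^6)$ be real. For $t\in[0,T]$, $\hbar$ small and $N\hbar^2\geq L^3$, define $r=r(t,N,\hbar)$ by
\begin{equation}\label{eq:thm2}
\mathcal D_N(t,\varphi)=\frac{2\pi L}N\Big(\int_0^t\!\!\iint\varphi\,\cQ(f)\dd x\dd\xi\dd s+r\Big).
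\end{equation}
If $T\leq T_0$, then $|r|\leq CL^{-1/2}$, where $C$ depends only on $g^\init$, $T$ and $\varphi$. If $T$ is arbitrary and there is no complete refocusing on $[0,T]$, then $r\to0$ as $\hbar\to0$, uniformly in $t$ and $N$.
\end{thm}

\begin{remark}
Let $f_N$ be the Wigner transform of $\op_{N:1}$, and let $W_N$ be the operator \eqref{eq:W} built from the potential of $\op_{N:1}$. Then \eqref{eq:thm2} says that, in the sense of distributions,
\[
\partial_tf_N+\xi\cdot\nabla_xf_N+iW_Nf_N=\frac{2\pi\log(1/\hbar)}N\big(\cQ(f)+o(1)\big).
\]
Both theorems cover the usual scaling $\hbar=N^{-1/3}$.
\end{remark}

\subsection{Discussion}

\subsubsection{Statistics}
Factorized density operators are the standard data when $N$ and $\hbar$ are independent parameters \cite{GMP,GPP}. They describe Maxwell--Boltzmann statistics, or the spatial state of a condensate of bosons with an internal degree of freedom. We do not treat mixed states of spinless bosons or of fermions.

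\subsubsection{The Coulomb logarithm}
In the proof, each dyadic scale between the de Broglie length $\hbar$ and the size of the system contributes the same amount to \eqref{eq:thm2}. This agrees with the rule used in plasma physics when the de Broglie length exceeds the classical distance of closest approach, which is $1/N$ here.

\subsubsection{Refocusing}
Condition~\eqref{eq:NF} allows conjugate points and caustics, since it only excludes that all nine entries of $\partial_\xi X$ vanish together. The model case that it rules out is an isotropic harmonic mean field, in which two particles that meet once meet again half a period later. We expect such repeated encounters to modify the collision term.

\section{Strategy}\label{sec:strategy}

\subsection{Square roots and quantum gradients}
Let $\hh=L^2(\R^3_x\times\R^3_\xi)$. The map $\chi\mapsto h^{3/2}\Op(\chi)$ is unitary from $\hh$ onto the Hilbert--Schmidt operators. On $\hh$ we use the commuting operators
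\[
k=-i\nabla_x,\qquad\eta=i\nabla_\xi,\qquad\Lambda=(1+|k|^2+|\eta|^2)^{1/2},
\]
and the $H^n$ norm $\n\chi_n=\n{\Lambda^n\chi}$. Up to factors $i$, the operators $k$ and $\eta$ correspond to the quantum gradients of \cite{LS}. Left and right multiplication of $\Op(\chi)$ by an operator $B$ define operators $B^l$ and $B^r$ on $\hh$. One has $x^{l,r}=x\pm\hbar\eta/2$ and $\opp^{l,r}=\xi\pm\hbar k/2$.

We write the solution of \eqref{eq:H} as $\op=h^3\Op(u)^2$, where $u$ is real, $u(0)=g^\init$ and
\begin{equation}\label{eq:W}
i\partial_tu=\sT u,\qquad\sT=\xi\cdot k+W,\qquad W=\frac{V(x^l)-V(x^r)}\hbar.
\end{equation}
We denote by $U(t,s)$ the unitary propagator of $\sT$, and set $U_2=U\otimes U$. Likewise $f=g^2$, where $g$ is the transport of $g^\init$ by the characteristics of \eqref{eq:VP}. Finally, let $\Psi\in\hh^{\otimes N}$ solve
\[
i\partial_t\Psi=\Big(\sum_j\xi_j\cdot k_j+\frac1{N-1}\sum_{i<j}w_{ij}\Big)\Psi,\qquad w=\frac{K(x_1^l-x_2^l)-K(x_1^r-x_2^r)}\hbar,
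\]
with $\Psi(0)=(g^\init)^{\otimes N}$. The generator is $(H_N^l-H_N^r)/\hbar$, so $\Psi$ represents a self-adjoint square root of $\op_N$. It is symmetric under permutations, and $\Tr(B\op_N)=\jb{B^l}_\Psi$.

\subsection{Excitations}
Let $P=|u\rangle\langle u|$, $Q=1-P$ and $\cN=\sum_jQ_j$. The equation for $\Psi$ reads
\[
i\partial_t\Psi=\Big(\sum_j\sT_j+\cV\Big)\Psi,\qquad\cV=\frac1{N-1}\sum_{i<j}v_{ij},\qquad v=w-W_1-W_2.
\]
The flow of $\sum_j\sT_j$ transports $P_j$, $Q_j$ and $\cN$. Since $\Op(u)$ is self-adjoint, $x^l$ and $x^r$ both have the distribution $\rho$ in the state $u$. Hence $P_1vP_1=P_2vP_2=0$, and $v$ is the sum of the following blocks:
\begin{equation}\label{eq:blocks}
\begin{array}{ll}
\text{pair:}&Q_1Q_2vP_1P_2\text{ and its adjoint},\\
\text{exchange:}&Q_1P_2vP_1Q_2\text{ and its adjoint},\\
\text{cubic:}&Q_1Q_2vQ_1P_2,\ Q_1Q_2vP_1Q_2\text{ and their adjoints},\\
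\text{quartic:}&Q_1Q_2vQ_1Q_2.
\end{array}
\end{equation}
In the pair and exchange blocks, $v$ can be replaced by $w$. For $F\in\hh\otimes\hh$, we set
\[
\widetilde F=Q_1Q_2F,\qquad\sR_F=|F\rangle\langle u\otimes u|,\qquad\Gamma_F=\Tr_1|F\rangle\langle F|.
\]
Thus $\jb{\chi',\Gamma_F\chi'}=\sup_{\n\chi=1}|\jb{\chi\otimes\chi',F}|^2$. The first pair block is $i\sR_{\widetilde S}$, where
\[
S:=-iw(u\otimes u).
\]

Estimating $\cN$ is Pickl's counting method \cite{Pi,KP}. It was applied to square roots of density operators in \cite{An} (see also \cite{LW}) and to the Hamiltonian form of the Vlasov equation in \cite{NP}. Cancellations between left and right multiplication are exploited for fermions in \cite{CLS}.

\subsection{The classical picture}
This paragraph is only a guide to the proof. As $\hbar\to0$, $S$ tends formally to $\nabla K(x_1-x_2)\cdot\DD(g\otimes g)$, which is not square integrable. Its part at frequency $2^j$ has squared norm of order $2^j$, up to $2^j\sim1/\hbar$. However, a pair created at this frequency leaves the region where $S$ acts after a time $2^{-j}$. Each dyadic scale therefore creates $O(1)$ excitations, which suggests $\cN\sim L$. The cubic and quartic blocks are harmless as long as $\cN\lesssim N\hbar^2$. This explains \eqref{eq:regime}.

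\subsection{Conventions}\label{sec:conv}
We assume that $\hbar$ is small, and in particular $L\geq1$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $g^\init$, $T$ and, in Section~\ref{sec:p2}, on $\varphi$.

To avoid questions of domains, in the quantum equations we replace $K$ by the potential $K_\delta$ with $\widehat K_\delta=e^{-\delta^2|q|^2}\widehat K$, where $0<\delta\leq\hbar$. All generators are then bounded perturbations of free transport, and time derivatives are justified by conjugating with the free transport group. All estimates are uniform in $\delta$.

The theorems follow by letting $\delta\to0$ at fixed $N$ and $\hbar$. Indeed, $H_N$ converges on the common core $H^2$, so $\op_N(t)$ converges in trace norm. The convergence of $u$ is part of Proposition~\ref{prop:reg}. By Hardy's inequality, the operators $[K_\delta(x_1-x_2),A_1]$ that enter $\mathcal D_N$ are bounded uniformly in $\delta$ and converge weakly.

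\section{Regularity and dispersion of the mean-field flow}\label{sec:one}

\begin{prop}\label{prop:reg}
Let $n\geq2$. For $\hbar$ small enough depending on $n$, and $0\leq\delta\leq\hbar$, Equation~\eqref{eq:W} has a unique solution $u\in C([0,T],H^n)$. It is real, depends continuously on $\delta$, and satisfies
\[
\n{u-g}_n+\n{\nabla V-\nabla V_f}_{H^{n+1}}\leq C_n\hbar,\qquad\int\jb q^n|\widehat V(q)|\dd q\leq C_n.
\]
\end{prop}

The proof is in Appendix~\ref{app:A}. We use it with $n=10$, except in the last step of Section~\ref{sec:main}. In the representation where $k$ and $\eta$ are diagonal,
\begin{equation}\label{eq:WF}
(W\chi)(k,\eta)=\int\widehat V(q)\,\frac{2i}\hbar\sin\Big(\frac{\hbar\,q\cdot\eta}2\Big)\chi(k-q,\eta)\dd q.
\end{equation}
This kernel is bounded by $|\widehat V(q)||q||\eta|$. For a multiplier $m(k,\eta)$ we have $i[\xi\cdot k,m]=k\cdot\nabla_\eta m$.

For $0<\lambda\leq1$, define
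\[
m_\lambda=\frac{k\cdot\eta}{\Lambda\jb\eta\jb{\lambda k}},\qquad D_\lambda=\frac{\jb k}{\jb{\lambda k}\jb\eta^3}.
\]
This is a variant of the multipliers used for averaging lemmas in \cite{JLT,AL}. Note that $|m_\lambda|\leq1$ and $\jb k|m_\lambda|\leq1/\lambda$.

\begin{lem}\label{lem:smooth}
Uniformly in $\lambda$, and for $\sigma\in\{-1,0,1\}$,
\begin{equation}\label{eq:Mourre}
i[\sT,m_\lambda]\geq D_\lambda-C,\qquad\n{[\sT,\Lambda^\sigma]\Lambda^{-\sigma}}\leq C.
\end{equation}
For any interval $I\subset[0,T]$, any $t\in[0,T]$ and any $F:I\to\hh\otimes\hh$,
\begin{equation}\label{eq:smooth}
\Big\|\Lambda_1^\sigma\int_IU_2(t,s)F(s)\dd s\Big\|^2\lesssim\int_I\big\|\jb{k_1}^{-1/2}\jb{\eta_1}^{3/2}\Lambda_1^\sigma F(s)\big\|^2\dd s.
\end{equation}
\end{lem}

\begin{proof}
Since $k\cdot\nabla_\eta(k\cdot\eta/\jb\eta)\geq|k|^2\jb\eta^{-3}$ and $|k|^2/\Lambda\geq\jb k-\jb\eta$,
\[
\jb{\lambda k}\,k\cdot\nabla_\eta m_\lambda\geq\frac{|k|^2}{\Lambda\jb\eta^3}-\frac{(k\cdot\eta)^2}{\Lambda^3\jb\eta}\geq\frac{\jb k}{\jb\eta^3}-2.
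\]
Moreover $|\nabla_km_\lambda|\lesssim\jb\eta^{-1}$, so \eqref{eq:WF} gives $\n{[W,m_\lambda]}\lesssim\int|q|^2|\widehat V|\lesssim1$. The second bound in \eqref{eq:Mourre} follows in the same way from $|k\cdot\nabla_\eta\Lambda|\leq\Lambda$ and $|\Lambda^\sigma(k,\eta)\Lambda^{-\sigma}(k-q,\eta)-1|\leq|q|/\jb\eta$.

For \eqref{eq:smooth}, by density we may assume that $F$ is smooth. Let $\chi(t)=\Lambda_1^\sigma\int_{I\cap[0,t]}U_2(t,s)F\dd s$. With $m_\lambda$ and $D_\lambda$ acting on the first particle, \eqref{eq:Mourre} gives
\[
\frac{\mathrm d}{\mathrm dt}\jb{2-m_\lambda}_\chi\leq-\n{D_\lambda^{1/2}\chi}^2+C\n\chi^2+6\,\n{D_\lambda^{1/2}\chi}\,\n{D_\lambda^{-1/2}\Lambda_1^\sigma F}\,\mathbf 1_I.
\]
We apply Young's inequality and Gr\"onwall's lemma, and let $\lambda\to0$. The part $s\geq t$ is treated backward in time with $2+m_\lambda$.
\end{proof}

The next lemma is only needed for Theorem~\ref{thm:2}. Its proof uses a weight of variable order, as in \cite{FS}.

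\begin{lem}\label{lem:disp}
If $s,t\in[0,T]$ and $|t-s|\leq T_0$, then
\[
\n{\jb{(t-s)k}^2\jb\eta^{-2}U(t,s)\chi}\lesssim\n{\jb\eta^2\chi}.
\]
\end{lem}

\begin{proof}
By time reversal we may assume $\tau=t-s>0$. For small $\hbar$, $B=\sup_t\int|q|^2|\widehat V|$ is at most $9B_f/8$, so $B\tau^2\leq3/16$. Choose smooth nondecreasing functions $\vartheta$ and $\mu$ such that $\vartheta=0$ on $[0,\frac14]$, $\vartheta=1$ on $[\frac12,\infty]$, $\mu=0$ on $[0,1]$ and $\mu(r)=2\log r$ for $r\geq2$. Set
\[
y=\eta-\tau k,\qquad r=|y|/|\eta|,\qquad\psi(t,k,\eta)=\vartheta(r)\,\mu(|y|).
\]
Then $\psi$ is smooth, $0\leq\mu(|y|)-\psi\leq\mu(|\eta|)$ and $\jb{\tau k}^2\jb\eta^{-2}\lesssim e^\psi\lesssim\jb y^2$. It therefore suffices to prove $\frac{\mathrm d}{\mathrm dt}\n{e^\psi U\chi}^2\lesssim\n{e^\psi U\chi}^2$. By \eqref{eq:WF} and Schur's test, this follows from the pointwise bound
\begin{equation}\label{eq:point}
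(\partial_t+k\cdot\nabla_\eta)\psi+|\eta|\int|q||\widehat V(q)|\,\big|\sinh\big(\psi(k+q)-\psi(k)\big)\big|\dd q\leq C.
\end{equation}

On the support of $\psi$ we have $\jb\eta\lesssim|y|$. Hence $|\nabla_k^j\psi|\lesssim\jb\eta^{-j}\log(2+|\eta|)$ for $j=1,2$. We use Taylor's formula when $|q|^2\leq\jb\eta$, and $e^{|\psi(k+q)-\psi(k)|}\lesssim\jb q^2\jb\eta^2$ otherwise. This gives
\[
|\eta|\,\big|\sinh(\psi(k+q)-\psi(k))\big|\leq|q||\eta||\nabla_k\psi|+C\jb q^8.
\]
The second term in \eqref{eq:point} is thus at most $B|\eta||\nabla_k\psi|+C\leq B\tau\vartheta'\mu+C$. Next, $(\partial_t+k\cdot\nabla_\eta)y=0$ and $k\cdot\eta\geq(1-r)|\eta|^2/\tau$. Therefore
\[
(\partial_t+k\cdot\nabla_\eta)\psi\leq-\frac{r(1-r)}\tau\,\vartheta'\mu\leq-\frac3{16\tau}\,\vartheta'\mu,
\]
and \eqref{eq:point} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:p1}

\subsection{Bounds on two-particle operators}
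For fixed $\eta_1,\eta_2,x_2$, the operator $K_\delta(x_1^l-x_2^l)$ is an average of translates of $K(x_1)$. By Hardy's inequality, $\n{K_\delta(x_1^l-x_2^l)F}\leq2\n{|k_1|F}$, and likewise on the right. Since $\n W\lesssim1/\hbar$,
\begin{equation}\label{eq:Hardy}
\n{vF}\lesssim\hbar^{-1}\n{\jb{k_1}F},\qquad\n{vP_1}+\n{vP_2}+\n S\lesssim\hbar^{-1}.
\end{equation}

The pair and exchange blocks satisfy better bounds. We call an operator on $\hh\otimes\hh$ \emph{admissible} if it is a sum of a fixed number of operators $\int c(q)E_q\otimes E'_{-q}\dd q$, where
\[
|c(q)|\lesssim|q|^{-1}\jb{\hbar q}^{-1},\qquad E_q^*=E_{-q},\qquad\n{e^{-iq\cdot x}E_qu}_7\lesssim1,
\]
and $E'$ has the same properties as $E$. The operator $w$ is admissible. Indeed, with $e_q^{l,r}=e^{iq\cdot x}e^{\pm i\hbar q\cdot\eta/2}$ and $d_q=(e_q^l-e_q^r)/\hbar$,
\begin{equation}\label{eq:wq}
w=\int\widehat K_\delta(q)\big(d_q\otimes e^l_{-q}+e^r_q\otimes d_{-q}\big)\dd q,\qquad\n{e^{-iq\cdot x}d_qu}_7\lesssim|q|\jb{\hbar q}^{-1}.
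\end{equation}

\begin{lem}\label{lem:adm}
Let $\omega>0$ satisfy $\omega(k)\lesssim\omega(q)\jb{k-q}^2$. For any family $F_q\in\hh\otimes\hh$,
\begin{equation}\label{eq:ortho}
\Big\|\omega(k_1)\jb{\eta_1}^3\int e^{iq\cdot(x_1-x_2)}F_q\dd q\Big\|^2\lesssim\int\omega(q)^2\n{\Lambda_1^7F_q}^2\dd q.
\end{equation}
Let $G$ be admissible, let $F=G(u\otimes u)$, and define $\sX_G$ by $\jb{\chi,\sX_G\chi'}=\jb{\chi\otimes u,G(u\otimes\chi')}$. Then, for $\sigma\in\{0,1\}$,
\begin{align}
\n{\omega(k_1)\jb{\eta_1}^3F}^2&\lesssim\int\frac{\omega(q)^2}{|q|^2\jb{\hbar q}^2}\dd q,\label{eq:HS}\\
|\jb{\chi\otimes\chi',F}|+|\jb{\chi,\sX_G\chi'}|&\lesssim\n{\jb\eta^{-2}\Lambda^{-\sigma}\chi}\,\n{\Lambda^{\sigma-1}\chi'}.\label{eq:opn}
\end{align}
The integral in \eqref{eq:HS} can be restricted to the supports of the functions $c$.
\end{lem}

\begin{proof}
The factor $e^{iq\cdot x_1}$ translates $k_1$ by $q$, and $e^{-iq\cdot x_2}$ is unitary. The Cauchy--Schwarz inequality in $q$ with the integrable weight $\jb{k_1-q}^{-4}$ gives \eqref{eq:ortho}, and \eqref{eq:HS} is a special case.

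Let $\Lambda_q=(1+|k-q|^2+|\eta|^2)^{1/2}$. Since $\Lambda\lesssim\jb q\Lambda_q$,
\[
|\jb{\chi,E_qu}|\lesssim\n{\Lambda_q^{-7}\chi}\lesssim\jb q^\sigma\n{\jb{k-q}^{-2}\jb\eta^{-2}\Lambda^{-\sigma}\chi}.
\]
The same bound holds for $|\jb{\chi',E'_{\pm q}u}|$, with $\pm q$ and $1-\sigma$ in place of $q$ and $\sigma$. Each term in \eqref{eq:opn} is bounded by the integral of $|c(q)|$ times two such factors. The function $\jb q|c(q)|$ is integrable on $|q|\leq1$ and bounded elsewhere. We conclude by the Cauchy--Schwarz inequality and $\int\n{\jb{k-q}^{-2}\chi}^2\dd q=C\n\chi^2$.
\end{proof}

We will use two more facts without comment. For $M\in\{D_\hbar^{-1/2},\Lambda,\Lambda^{-1}\}$ we have $MQ=(1-|Mu\rangle\langle M^{-1}u|)M$, and the first factor is bounded. For symmetric $\Phi$ we have $\n{Q_1\cdots Q_j\Phi}^2\leq N^{-j}\jb{\cN^j}_\Phi$, with equality if $j=1$.

\subsection{The number of excitations}

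\begin{prop}\label{prop:N}
Under the assumptions of Theorem~\ref{thm:1}, $\jb{\cN^3}_{\Psi(t)}\lesssim L^3$ for $t\in[0,T]$.
\end{prop}

\begin{proof}
As in \cite{RS}, we first study a truncated dynamics. Let $M=N\hbar^2$ and $\mathbf 1_M=\mathbf 1(\cN\leq M)$. Let $\Psi^M$ solve
\[
i\partial_t\Psi^M=\Big(\sum_j\sT_j+\mathbf 1_M\cV\mathbf 1_M\Big)\Psi^M,\qquad\Psi^M(0)=\Psi(0).
\]
Then $\Psi^M$ is symmetric and $\mathbf 1_M\Psi^M=\Psi^M$.

\step{1} \emph{The weight.} Let $m=m_\hbar$, $D=D_\hbar$ and $\theta(t)=e^{-\kappa t}$, where $\kappa$ will be chosen large. Set
\[
a=Q(2-m)Q,\qquad b=1+\theta a,\qquad\Phi=(b^{1/2})^{\otimes N}\Psi^M,\qquad y=\n\Phi^2.
\]
We have $Q\leq a\leq3Q$, and $b$ commutes with $P$. Put
\[
\Theta=Q_1b_1^{-1/2}\Phi,\qquad\Phi'=(b_1b_2)^{-1/2}\Phi,\qquad n_j=\jb{\cN^j}_\Phi.
\]
Note that $n_2\leq Mn_1$ and $n_1/4\leq N\n\Theta^2\leq n_1$. By \eqref{eq:Mourre}, $\partial_tb+i[\sT,b]\leq\theta\,Q(C-\kappa-D)Q$. Since $b^{\otimes N}$ commutes with $\mathbf 1_M$, for $\kappa\geq C$ we obtain
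\begin{equation}\label{eq:y}
y'\leq-\tfrac14\theta(\kappa-C)\,n_1-\theta N\n{D_1^{1/2}\Theta}^2+\tfrac N2\,\big|\jb{[v_{12},b_1b_2]}_{\Phi'}\big|.
\end{equation}

\step{2} \emph{The interaction.} Let $v''$ be the quartic block and $v'=v-v''$. On the range of $Q$ we have $b=1+2\theta-\theta QmQ$. By \eqref{eq:Hardy} and $\jb k|m|\leq1/\hbar$, it follows that $\n{[v'',b_1b_2]}\lesssim\theta\hbar^{-2}$. The contribution of $v''$ to \eqref{eq:y} is therefore at most
\[
C\theta N\hbar^{-2}\n{Q_1Q_2\Phi}^2\leq C\theta n_2/M\leq C\theta n_1.
\]
Next, $b_1b_2-1=\theta(a_1\bar b_2+\bar b_1a_2)$ with $\bar b=(1+b)/2$. By symmetry, the contribution of $v'$ is at most $2\theta N|\jb{a_1\bar b_2v'}_{\Phi'}|$. Only the blocks of \eqref{eq:blocks} that begin with $Q_1$ appear here.

By \eqref{eq:opn}, the exchange block contributes at most $C\theta N\n{Q_1\Phi}\n{Q_2\Phi}=C\theta n_1$. By \eqref{eq:Hardy}, the cubic blocks contribute at most
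\[
C\theta N\hbar^{-1}\n{Q_1Q_2\Phi}\n{Q_1\Phi}\leq C\theta(n_1n_2/M)^{1/2}\leq C\theta n_1.
\]
For the pair block we write
\[
\jb{a_1\bar b_2\sR_{\widetilde S}}_{\Phi'}=\jb{D_1^{1/2}\Theta,\sR_F\Phi},\qquad F=\big((2-m)D^{-1/2}Q\big)_1\big(b^{-1/2}\bar b\,Q\big)_2\,S.
\]
By \eqref{eq:HS} with $\omega^2=\jb{\hbar k}/\jb k$,
\[
\n F^2\lesssim\n{D_1^{-1/2}S}^2\lesssim\int_0^\infty\frac{\mathrm dr}{\jb r\jb{\hbar r}}\lesssim L.
\]
By \eqref{eq:opn} and $D^{-1/2}\leq\jb\eta^{3/2}$, we also have $\Gamma_F\leq CQ$. Inequality~\eqref{eq:B2} then bounds the contribution of the pair block by
\[
C\theta N\n{D_1^{1/2}\Theta}\Big(\frac{Ly+n_1}N\Big)^{1/2}\leq\theta N\n{D_1^{1/2}\Theta}^2+C\theta(Ly+n_1).
\]
None of the constants depends on $\kappa$. For $\kappa$ large, \eqref{eq:y} thus gives $y'\leq CLy$. Since $y(0)=1$ and $b^{\otimes N}\geq(1+\theta)^{\cN}$, there is $c>0$ such that
\begin{equation}\label{eq:exp}
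\jb{e^{2c\cN}}_{\Psi^M}\leq e^{CL}\qquad\text{on }[0,T].
\end{equation}
In particular $\jb{\cN^3}_{\Psi^M}\lesssim L^3$.

\step{3} \emph{Removing the truncation.} The quartic block preserves $\cN$. The other blocks change it by at most two and have norm $O(1/\hbar)$. By Duhamel's formula and \eqref{eq:exp},
\[
\n{\Psi-\Psi^M}\leq\int_0^T\n{(1-\mathbf 1_M)\cV\Psi^M}\dd t\lesssim\frac N\hbar\sup_t\n{\mathbf 1(\cN>M-2)\Psi^M}\lesssim\frac N\hbar\,e^{CL-cM}.
\]
Hence $\n{\cN^{3/2}(\Psi-\Psi^M)}\lesssim M^{5/2}e^{(C+6)L-cM}$. This is bounded if $M\geq C_*L$ with $C_*$ large.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $\gamma^{(\ell)}$ be the $\ell$-particle marginal of $|\Psi\rangle\langle\Psi|$. Since $1-P_1\cdots P_\ell\leq Q_1+\dots+Q_\ell$,
\[
\Tr|\gamma^{(\ell)}-P^{\otimes\ell}|\leq2\big(1-\Tr(\gamma^{(\ell)}P^{\otimes\ell})\big)^{1/2}\leq2\big(\ell\jb\cN_\Psi/N\big)^{1/2}.
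\]
Testing against operators $B^l$ with $\n B\leq1$ and using Proposition~\ref{prop:N} gives \eqref{eq:thm1a}.

Next, $\Tr|\op-h^3\Op(g)^2|\leq2\n{u-g}\lesssim\hbar$. By the Weyl calculus \cite[Chapters~7 and~9]{DiS}, $\Op(g)^2-\Op(g^2)=\hbar\Op(e)$ with $e$ bounded in the Schwartz space, and $h^3\Tr|\Op(e)|$ is bounded by a Schwartz seminorm of $e$. Thus $\Tr|\op-\op_f|\lesssim\hbar$, in agreement with \cite[Theorem~1.1]{LS}. Since $\sqrt{L/N}\lesssim\hbar$, \eqref{eq:thm1b} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}\label{sec:p2}

We now assume $N\hbar^2\geq L^3$, and set $\nu=\sqrt{L/N}\leq\hbar/L$. By Proposition~\ref{prop:N},
\begin{equation}\label{eq:count}
\n{Q_1\cdots Q_j\Psi}\lesssim\nu^j\quad(j\leq3),\qquad N\hbar^{-1}\nu^3\leq1,\qquad N\hbar^{-2}\nu^4\leq1.
\end{equation}
So $N\jb B_\Psi=O(1)$ if $\n B\lesssim\hbar^{-1}$ and $B$ carries three projections $Q$ in total on its two sides. The same is true if $\n B\lesssim\hbar^{-2}$ and $B$ carries four.

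\subsection{Reduction to the pair amplitude}
We first show that only $O(1)$ excitations have low frequency.

\begin{lem}\label{lem:low}
On $[0,T]$ we have $\mathcal E:=N\n{\Lambda_1^{-1}Q_1\Psi}^2\lesssim1$.
\end{lem}

\begin{proof}
Let $a=Q\Lambda^{-2}Q$. By \eqref{eq:Mourre}, $\mathcal E'\leq C\mathcal E+2N|\jb{a_1v_{12}}_\Psi|$. By \eqref{eq:Hardy} and \eqref{eq:count}, the cubic and quartic blocks contribute $O(1)$. The exchange block contributes $O(\mathcal E)$, since $\sX_w\Lambda$ is bounded by \eqref{eq:opn}. The pair block gives $2N|\jb{\Lambda_1^{-1}Q_1\Psi,\sR_F\Psi}|$ with $F=\Lambda_1^{-1}\widetilde S$. Lemma~\ref{lem:adm} gives $\n F\lesssim1$ and $\Gamma_F\leq Ca$, so this is $O(1+\mathcal E)$ by \eqref{eq:B2}. We conclude by Gr\"onwall's lemma, since $\mathcal E(0)=0$.
\end{proof}

Fix $t_*\in[0,T]$ and let
\[
G=\Big(\frac i{2\hbar}[K_\delta(x_1-x_2),A_1+A_2]\Big)^l.
\]
The first equation of the BBGKY hierarchy gives
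\begin{equation}\label{eq:BBGKY}
\mathcal D_N(t_*,\varphi)=\int_0^{t_*}\Tr\big(G(\gamma^{(2)}-\gamma^{(1)}\otimes\gamma^{(1)})\big)\dd t.
\end{equation}
Hardy's inequality, $\n{|\opp|A}\lesssim1$ and $\n{A^lu}_1\lesssim1$ give $\n G\lesssim\hbar^{-2}$ and $\n{GP_j}\lesssim\hbar^{-1}$. Moreover,
\begin{equation}\label{eq:Gq}
G=\frac12\int\widehat K_\delta(q)\big(\mathsf C_q\otimes e^l_{-q}+e^l_q\otimes\mathsf C_{-q}\big)\dd q,\qquad\mathsf C_q=\Big(\frac i\hbar[e^{iq\cdot x},A]\Big)^l=e_q^l\Op(\varphi_q)^l,
\end{equation}
where $\varphi_q(x,\xi)=\frac i\hbar(\varphi(x,\xi)-\varphi(x,\xi+\hbar q))$. By \eqref{eq:B3}, $\n{e^{-iq\cdot x}\mathsf C_qu}_7\lesssim|q|\jb{\hbar q}^{-1}$, so $G$ is admissible.

Let $Z$ be the part of $G(u\otimes u)$ that comes from $|q|\leq\hbar^{-3}$ in \eqref{eq:Gq}. It is symmetric, and $\n{G(u\otimes u)-Z}^2\lesssim\hbar$ by \eqref{eq:HS}.

\begin{prop}\label{prop:red}
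We have $N\mathcal D_N(t_*,\varphi)=2\operatorname{Re}\mathcal I+O(\sqrt L)$, where
\[
\mathcal I=\iint_{0<s<t<t_*}\jb{Z(t),U_2(t,s)S(s)}\dd s\dd t.
\]
\end{prop}

\begin{proof}
\step{1} Write $P_2GP_2=\mathsf g\otimes P$. We may replace $G$ in \eqref{eq:BBGKY} by $G^\circ=G-\mathsf g_1-\mathsf g_2+\jb{\mathsf g}_u$, because one-particle operators do not contribute. Since $P_jG^\circ P_j=0$, this operator decomposes as in \eqref{eq:blocks}.

In both states $\gamma^{(2)}$ and $\gamma^{(1)}\otimes\gamma^{(1)}$, the cubic and quartic blocks have expectation $O(1/N)$ by \eqref{eq:count}. By \eqref{eq:opn} and Lemma~\ref{lem:low}, the exchange blocks have expectation at most $C\n{\Lambda_1^{-1}Q_1\Psi}\n{Q_1\Psi}\lesssim\sqrt L/N$. In the product state, the first pair block has expectation $\jb{\chi\otimes\chi,G(u\otimes u)}$ with $\chi=Q\gamma^{(1)}u$. This obeys the same bound, since $\n{\Lambda^{-\sigma}\chi}\leq\n{\Lambda_1^{-\sigma}Q_1\Psi}$. In the remaining term, replacing $G(u\otimes u)$ by $Z$ costs $O(\hbar^{1/2}\nu^2)$. Hence
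\begin{equation}\label{eq:red1}
N\mathcal D_N(t_*,\varphi)=2\operatorname{Re}\int_0^{t_*}N\jb{\sR^*_{\widetilde Z}}_\Psi\dd t+O(\sqrt L).
\end{equation}

\step{2} Let $\beta(s)=\int_s^{t_*}U_2(s,t)Z(t)\dd t$. By \eqref{eq:smooth} and \eqref{eq:HS},
\[
\n\beta^2\lesssim\int_0^\infty\frac{\mathrm dr}{\jb r\jb{\hbar r}^2}\lesssim L,\qquad\n{\Lambda_1\beta}^2\lesssim\int_0^{\hbar^{-3}}\frac{\jb r\dd r}{\jb{\hbar r}^2}\lesssim\frac L{\hbar^2}.
\]
Since $U_2$ acts unitarily on each factor, \eqref{eq:opn} gives $\Gamma_{\widetilde\beta}\leq CQ$. Let $\sR=(\sR_{\widetilde\beta})_{12}$. By \eqref{eq:Hardy},
\begin{equation}\label{eq:R}
\n\sR\lesssim\sqrt L,\qquad\n{v_{12}\sR}+\n{v_{13}\sR}\lesssim\hbar^{-2}\sqrt L.
\end{equation}
The quantity $\jb{\sR^*}_\Psi$ vanishes at $s=0$ and at $s=t_*$, and $\partial_s\sR+i[\sT_1+\sT_2,\sR]=-\sR_{\widetilde Z}$. Therefore
\begin{equation}\label{eq:red2}
\int_0^{t_*}N\jb{\sR^*_{\widetilde Z}}_\Psi\dd s=\frac N{N-1}\int_0^{t_*}\Big(\jb{i[v_{12},\sR^*]}_\Psi+2(N-2)\jb{i[v_{13},\sR^*]}_\Psi\Big)\dd s.
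\end{equation}

The first commutator contains the term
\[
-i\jb{\sR^*v_{12}P_1P_2}_\Psi=\jb{\widetilde\beta,S}\n{P_1P_2\Psi}^2=\jb{\widetilde\beta,S}+O(\hbar^{-1}\sqrt L\,\nu^2).
\]
By \eqref{eq:Hardy} and \eqref{eq:R}, its other terms are $O(\sqrt L(\hbar^{-1}\nu+\hbar^{-2}\nu^2))=O(1)$. Also $\n{S-\widetilde S}\lesssim1$ by \eqref{eq:opn}, so $\jb{\widetilde\beta,S}=\jb{\beta,S}+O(\sqrt L)$.

\step{3} We show that $N\jb{[v_{13},\sR^*]}_\Psi=O(\sqrt L)$. The operator $v_{13}\sR^*=Q_1v_{13}P_1\sR^*Q_1Q_2$ carries three projections $Q$ and has norm $O(\hbar^{-1}\sqrt L)$, so \eqref{eq:count} applies.

In $\sR^*v_{13}=\sR^*Q_1v_{13}Q_2$ we decompose $Q_1v_{13}$ by \eqref{eq:blocks}, and note that $Q_3$ commutes with $\sR^*$. The cubic blocks give terms with three projections $Q$ and norm $O(\hbar^{-1}\sqrt L)$. The quartic block gives a term with four, and norm $O(\hbar^{-2}\sqrt L)$. These are again covered by \eqref{eq:count}.

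For the pair block, \eqref{eq:B1} and $\Gamma_{\widetilde S}\leq CQ\Lambda^{-2}Q$ give
\[
|\jb{\sR\Psi,(\sR_{\widetilde S})_{13}\Psi}|\lesssim\n{Q_2\Psi}\,\n{\Lambda_3^{-1}Q_3\Psi}\lesssim\sqrt L/N.
\]
For the exchange block, let $F=(\Lambda\sX_w^*\otimes1)\widetilde\beta$. Then $\n F^2\lesssim L$, $\Gamma_F\leq CQ$ and
\[
|\jb{\sR^*Q_1P_3v_{13}P_1Q_3}_\Psi|=|\jb{\Lambda_3^{-1}Q_3\Psi,(\sR_F)_{32}P_1\Psi}|.
\]
This is $O(\sqrt L/N)$ by \eqref{eq:B2}, using the symmetry in the particles $2,4,\dots,N$.

Since $|\jb{\beta,S}|/N\lesssim1$, the right-hand side of \eqref{eq:red2} equals $\int_0^{t_*}\jb{\beta,S}\dd s+O(\sqrt L)=\mathcal I+O(\sqrt L)$. With \eqref{eq:red1}, this proves the proposition.
\end{proof}

\subsection{The Coulomb logarithm}\label{sec:main}
The quantity $\mathcal I$ does not depend on $N$. Theorem~\ref{thm:2} follows from Proposition~\ref{prop:red} and the next proposition.

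\begin{prop}\label{prop:main}
Uniformly in $t_*$ and $\delta$, the difference $\mathcal I-\pi L\int_0^{t_*}\!\iint\varphi\,\cQ(f)$ is $O(1)$ if $T\leq T_0$. It is $o(L)$ if there is no complete refocusing on $[0,T]$.
\end{prop}

\begin{proof}
\step{1} \emph{Dyadic pieces.} Let $\Pi_0=\mathbf 1(|k_1|\leq1)$ and $\Pi_j=\mathbf 1(2^{j-1}<|k_1|\leq2^j)$ for $j\geq1$. Let $K_j$ be the corresponding pieces of $K$. Let $F$ be $S$ or $Z$. By \eqref{eq:HS} with $\omega_j=\min(\jb k2^{-j},2^j/\jb k)^2$,
\begin{equation}\label{eq:Aj}
\n{\jb{\eta_1}^3\Pi_jF}\lesssim\alpha_j:=2^{j/2}\jb{\hbar2^j}^{-1}.
\end{equation}
With $\DD=\nabla_{\xi_1}-\nabla_{\xi_2}$, define the smooth compactly supported vector fields
\[
Y_S=\DD(g\otimes g),\qquad Y_Z=-\tfrac12\big(\nabla_\xi\varphi(x_1,\xi_1)-\nabla_\xi\varphi(x_2,\xi_2)\big)\,g\otimes g.
\]
We expand \eqref{eq:wq} and \eqref{eq:Gq}, using $\n{u-g}_{10}\lesssim\hbar$, \eqref{eq:B3} and $\delta\leq\hbar$. This gives
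\[
F=\int e^{iq\cdot(x_1-x_2)}F_q\dd q,\qquad\big\|\Lambda_1^7\big(F_q-i\widehat K(q)\,q\cdot Y_F\big)\big\|\lesssim\hbar\jb q/|q|.
\]
By \eqref{eq:ortho}, $\n{\Pi_j(F-\nabla K(x_1-x_2)\cdot Y_F)}\lesssim\hbar2^{3j/2}$.

Let $Y_F^\flat(t,x_2,\xi_1,\xi_2)$ be the restriction of $Y_F$ to $x_1=x_2$. For $|k_1|\geq1$, the Fourier transform in $x_1$ of $\nabla K(x_1-x_2)\cdot(Y_F-Y_F^\flat)$ is $O(|k_1|^{-2})$, because the gradient of $q\widehat K(q)$ is $O(|q|^{-2})$ and $Y_F$ is smooth. It has compact support in the other variables. Hence, for $j\geq1$,
\begin{equation}\label{eq:flat}
\n{\Pi_jF-F_j^\flat}\lesssim2^{j/2}(\hbar2^j+2^{-j}),\qquad F_j^\flat:=\nabla K_j(x_1-x_2)\cdot Y_F^\flat.
\end{equation}

If $T\leq T_0$, we call all pairs $s<t$ \emph{near}. Otherwise we cut $[0,t_*]$ at the multiples of $T_0/2$, and call a pair near if $s$ and $t$ lie in the same interval or in adjacent ones. With $\tau=t-s$, the near pairs are given in both cases by $0<\tau<\tau_*(t)$, where $\min(t,T_0/2)\leq\tau_*(t)\leq T_0$. We write
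\[
\mathcal I_{jl}(t,s)=\jb{\Pi_lZ(t),U_2(t,s)\Pi_jS(s)},\qquad n=\max(j,l),\qquad J=\lfloor\log_2(1/\hbar)\rfloor.
\]

\step{2} \emph{Near times.} We apply Lemma~\ref{lem:disp} to $U(t,s)$ if $l\geq j$, and to $U(s,t)$ otherwise. With \eqref{eq:Aj}, this gives
\begin{equation}\label{eq:decay}
|\mathcal I_{jl}|\lesssim\alpha_j\alpha_l\jb{\tau2^n}^{-2}.
\end{equation}
The integral of this bound in $\tau$ is at most $C2^{-|j-l|/2}\jb{\hbar2^n}^{-1}$. So the terms with $n>J$ or $\min(j,l)=0$ contribute $O(1)$ in total.

Let $1\leq j,l\leq J$ and $\zeta=\xi_1-\xi_2$. Define
\[
\Xi_j(t)=\nabla K_j(x_1-x_2-\tau\zeta)\cdot Y_S^\flat(t),
\]
so that $\Xi_j(s)=S_j^\flat(s)$. The first factor is constant along free transport, and $\n{W\chi}\lesssim\n{|\eta|\chi}$. Hence $\n{(\partial_t+i\sT_1+i\sT_2)\Xi_j}\lesssim2^{j/2}\jb{\tau2^j}$, and
\[
\n{U_2(t,s)S_j^\flat(s)-\Xi_j(t)}\lesssim2^{-j/2}\jb{\tau2^j}^2.
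\]
The scalar product $\jb{Z_l^\flat(t),\Xi_j(t)}$ vanishes for $l\neq j$. For $l=j$, Plancherel's theorem in $x_1$ shows that it equals
\[
M_j(t,\tau)=-\frac14\iiint\DD(\varphi+\varphi_*)\cdot B_j(\tau\zeta)\,\DD(ff_*)\dd x\dd\xi\dd\xi_*,
\]
where $\zeta=\xi-\xi_*$ and
\[
B_j(y)=\frac2\pi\int_{2^{j-1}<|q|\leq2^j}\frac{q\otimes q}{|q|^4}\cos(q\cdot y)\dd q.
\]
Integration by parts in $\xi$ gives $|M_j|\lesssim2^j\jb{\tau2^j}^{-2}$. Let $e_{jl}=2^{-\min(j,l)}+\hbar2^n$. From \eqref{eq:flat} and \eqref{eq:decay} we get
\[
|\mathcal I_{jl}-\mathbf 1_{j=l}M_j|\lesssim2^{(j+l)/2}\min\big(\jb{\tau2^n}^{-2},\,e_{jl}\jb{\tau2^n}^2\big).
\]
The integral of this bound in $\tau$ is at most $C2^{-|j-l|/2}e_{jl}^{1/4}$, whose sum over $1\leq j,l\leq J$ is $O(1)$. Extending the integrals of the $M_j$ from $\tau<\tau_*(t)$ to all $\tau>0$ costs at most $C\sum_j\int_0^T\jb{2^j\tau_*(t)}^{-1}\dd t=O(1)$.

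Finally, as distributions in $\zeta$, we have $\int_0^\infty\cos(\tau q\cdot\zeta)\dd\tau=\pi\delta_0(q\cdot\zeta)$. Integrating over the plane $\zeta^\perp$ gives $\int_0^\infty B_j(\tau\zeta)\dd\tau=2\pi\log2\;\mathsf a(\zeta)$. The weak form of \eqref{eq:Landau} is
\[
\iint\varphi\,\cQ(f)=-\frac12\iiint\DD(\varphi+\varphi_*)\cdot\mathsf a(\zeta)\,\DD(ff_*).
\]
Hence $\int_0^\infty M_j\dd\tau=\pi\log2\iint\varphi\,\cQ(f)$ for every $j$. Since $J\log2=L+O(1)$, the near pairs contribute $\pi L\int_0^{t_*}\!\iint\varphi\,\cQ(f)+O(1)$. This settles the case $T\leq T_0$.

\step{3} \emph{Distant times.} The remaining pairs form a bounded number of rectangles $I'\times I$ on which $t-s\geq T_0/2$. Fix one of them. The integral of $\mathcal I_{jl}$ over it is
\[
\mathcal J_{jl}=\Big\langle\int_{I'}U_2(0,t)\Pi_lZ\dd t,\int_IU_2(0,s)\Pi_jS\dd s\Big\rangle.
\]
By \eqref{eq:smooth} and \eqref{eq:Aj}, both vectors are bounded, and the choice $\sigma=\pm1$ gives $|\mathcal J_{jl}|\lesssim2^{-|j-l|}\jb{\hbar2^j}^{-1}$. To prove $\sum_{j,l}\mathcal J_{jl}=o(L)$, it therefore suffices to show that $\mathcal J_{jl}\to0$ along any sequence with $l-j$ fixed, $\eps:=2^{-j}\to0$ and $\hbar/\eps\to0$.

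By \eqref{eq:flat}, interpolated with the bound $\n{\jb{\eta_1}^3(\Pi_jS-S_j^\flat)}\lesssim2^{j/2}$, and by \eqref{eq:smooth}, we may replace $\Pi_jS$ by $S_j^\flat$. We have $S_j^\flat=F[\mathfrak a_0]$, where
\[
F[\mathfrak a]=\eps\int e^{iq\cdot(x_1-x_2)}\mathfrak a(s,x_2,\xi_1,\xi_2,\eps q)\dd q,\qquad\mathfrak a_0=i\,\mathbf 1_{\frac12<|p|\leq1}\,\widehat K(p)\,p\cdot Y_S^\flat,
\]
and $p$ denotes the last variable. On $|k_1|\geq1/(2\eps)$ we have $\jb{k_2}^{-1/2}\leq2\eps^{1/2}+4\eps|k_1+k_2|$, and $(k_1+k_2)F[\mathfrak a]=F[-i\nabla_{x_2}\mathfrak a]$. We apply \eqref{eq:smooth} in the \emph{second} particle. For $\mathfrak a$ supported in $\frac12\leq|p|\leq1$, this gives
\begin{equation}\label{eq:second}
\Big\|\int_IU_2(0,s)F[\mathfrak a]\dd s\Big\|\lesssim\n{\jb{\eta_2}^{3/2}\mathfrak a}_{L^2}+\eps^{1/2}\n{\jb{\eta_2}^{3/2}\nabla_{x_2}\mathfrak a}_{L^2}.
\end{equation}

Let $\mathfrak B$ be the compact set of $(s,z,p)$ such that $z\in\operatorname{supp}f(s)$, $\frac12\leq|p|\leq1$ and $\partial_\xi X(t,s,z)p=0$ for some $t\in[s+T_0/2,T]$. The matrix $\partial_\xi X$ solves the Jacobi equation $Y''=-\nabla^2V_f(t,X)Y$, whose conjugate times are isolated. By \eqref{eq:NF}, for almost every $(s,z)$ the section of $\mathfrak B$ lies in finitely many planes. Thus $\mathfrak B$ has measure zero.

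We can therefore choose a smooth cutoff $\vartheta(s,x_2,\xi_1,p)$, vanishing near $\mathfrak B$ and near $|p|\in\{\frac12,1\}$, such that $\n{(1-\vartheta)\jb{\eta_2}^{3/2}\mathfrak a_0}_{L^2}$ is as small as we wish. As $\vartheta$ does not depend on $\xi_2$, \eqref{eq:second} shows that it is enough to treat the fixed smooth amplitude $\mathfrak a=\vartheta\mathfrak a_0$. We claim that, on $I'\times I$,
\begin{equation}\label{eq:Egorov}
\n{\jb{\eta_1}^{-2}U_2(t,s)F[\mathfrak a](s)}\leq C_{\mathfrak a}\,\eps^{3/2}.
\end{equation}
Since $\n{\jb{\eta_1}^2\Pi_lZ}=O(\eps^{-1/2})$, the claim finishes the proof.

\step{4} \emph{Proof of \eqref{eq:Egorov}.} This is Egorov's argument in the Weyl calculus $\Op_\eps$ on $\hh$ with parameter $\eps$ \cite{DiS}. Let $(\bar k,\bar\eta)$ be the symbols of $(\eps k,\eps\eta)$. The operator $\eps\sT$ has the symbol
\[
\xi\cdot\bar k+\int_{-1/2}^{1/2}\bar\eta\cdot\nabla V\big(t,x+\sigma\tfrac\hbar\eps\bar\eta\big)\dd\sigma.
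\]
By Proposition~\ref{prop:reg}, any fixed number of its derivatives are polynomially bounded, uniformly for small $\hbar$. Its Hamiltonian flow converges locally uniformly to the flow of
\[
\dot x=\xi,\qquad\dot\xi=-\nabla V_f,\qquad\dot{\bar\eta}=\bar k,\qquad\dot{\bar k}=-\nabla^2V_f\,\bar\eta.
\]
The trajectory that starts from $(z,\bar k,\bar\eta)=(z,p,0)$ at time $s$ has $\bar\eta(t)=\partial_\xi X(t,s,z)p$.

After a finite partition of unity applied to $\mathfrak a$, there is thus $\chi\in C_c^\infty(\R^{12})$ with the following two properties. First, $\chi=1$ near all points $(x_2,\xi_1,p,0)$ that come from the support of $\mathfrak a$. Second, for $s$ in the time support of $\mathfrak a$ and $t\geq s+T_0/2$, the symbol $\chi_{t,s}$ obtained by transporting $\chi$ from $s$ to $t$ is supported in $|\bar\eta|\geq c>0$.

The first property and nonstationary phase give $(1-\Op_\eps(\chi))_1F[\mathfrak a]=O(\eps^\infty)$. By the Weyl calculus, $\partial_t\Op_\eps(\chi_{t,s})+i[\sT,\Op_\eps(\chi_{t,s})]=O(\eps^2)$ in operator norm. Hence
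\[
U(t,s)\Op_\eps(\chi)=\Op_\eps(\chi_{t,s})U(t,s)+O(\eps^2).
\]
The second property gives $\n{\jb\eta^{-2}\Op_\eps(\chi_{t,s})}=O(\eps^2)$. Since $\n{F[\mathfrak a]}=O(\eps^{-1/2})$, \eqref{eq:Egorov} follows.
\end{proof}

\appendix

\section{Propagation of regularity}\label{app:A}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
In this proof the constants also depend on $n$. Let $\check\chi(x,\eta)$ be the unitary partial Fourier transform that diagonalizes $\eta$. The density of $h^3\Op(u)^2$ is $\rho=\varrho[u,u]$, where
\[
\varrho[\chi,\chi'](x)=\int\big(\overline{\check\chi}\,\check\chi'\big)(x-\hbar\eta/2,\eta)\dd\eta.
\]
Since $H^n(\R^3)$ is an algebra, Minkowski's inequality gives
\[
\n{\varrho[\chi,\chi']}_{L^1\cap H^n}\lesssim\n\chi_n\n{\chi'}_n,\qquad\n{\varrho[g,g]-\rho_f}_{L^1\cap H^n}\lesssim\hbar\n g_{n+2}^2.
\]
In Fourier variables we see that
\[
\n{\nabla K_\delta*\rho}_{H^{n+1}}+\int\jb q^n|\widehat{K_\delta*\rho}|\dd q\lesssim\n\rho_{L^1\cap H^n},\qquad|\widehat K-\widehat K_\delta|\lesssim\delta^2.
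\]
For fixed $\hbar$, the map $u\mapsto Wu$ is therefore locally Lipschitz on $H^n$ and continuous in $\delta\geq0$. This gives a unique local solution, which depends continuously on $\delta$ and can be continued while its norm stays bounded. It is real because $i\sT$ commutes with complex conjugation.

Let $e=u-g$. As long as $\n e_n\leq1$, the bounds above give $\n{\nabla V-\nabla V_f}_{H^{n+1}}\lesssim\hbar+\n e_n$. We have
\[
\partial_te+i\sT e=-i(W-\eta\cdot\nabla V_f)g,\qquad W=\int_{-1/2}^{1/2}\eta\cdot\nabla V(x+\sigma\hbar\eta)\dd\sigma.
\]
Multiplication by a function in $H^n(\R^3)$ is bounded on $H^j(\R^3)$ for $0\leq j\leq n$. Applying this for each $\eta$, we find that the right-hand side of the equation is $O(\hbar+\n e_n)$ in $H^n$. For the same reason, $\n{[k^\alpha\eta^{\alpha'},W]e}\lesssim\n{\nabla^2V}_{H^n}\n e_n$ for $|\alpha|+|\alpha'|\leq n$, since the commutator trades at least one factor $k$ for one factor $\eta$. The commutator with $\xi\cdot k$ trades one factor $\eta$ for one factor $k$. Hence
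\[
\n{e(t)}_n\lesssim\int_0^t(\hbar+\n e_n)\dd s,
\]
and so $\n e_n\leq C_n\hbar$. For small $\hbar$, the condition $\n e_n\leq1$ thus persists up to time $T$.
\end{proof}

\section{Operator inequalities}

The next lemma is a form of the symmetrization argument of \cite{Pi,KP}.

\begin{lem}
For $F,F'\in\hh\otimes\hh$ and $\Phi\in\hh^{\otimes N}$,
\begin{equation}\label{eq:B1}
|\jb{(\sR_F)_{12}\Phi,(\sR_{F'})_{13}\Phi}|^2\leq\jb{(\Gamma_F)_2}_\Phi\,\jb{(\Gamma_{F'})_3}_\Phi.
\end{equation}
If $\Theta$ and $\Phi$ are symmetric in the particles $2,\dots,n$, then
\begin{equation}\label{eq:B2}
|\jb{\Theta,(\sR_F)_{12}\Phi}|^2\leq\n\Theta^2\Big(\frac{\n F^2\n\Phi^2}{n-1}+\jb{(\Gamma_F)_2}_\Phi\Big).
\end{equation}
\end{lem}

\begin{proof}
Write $F=\sum_je_j\otimes F_j$ and $F'=\sum_je_j\otimes F_j'$ in an orthonormal basis $(e_j)$, so that $\Gamma_F=\sum_j|F_j\rangle\langle F_j|$. Then
\[
(\sR_F)_{12}^*(\sR_{F'})_{13}=\sum_jP\otimes|u\rangle\langle F_j|\otimes|F_j'\rangle\langle u|,
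\]
and \eqref{eq:B1} follows from the Cauchy--Schwarz inequality. In \eqref{eq:B2}, symmetry allows us to replace $(\sR_F)_{12}\Phi$ by $\frac1{n-1}\sum_{j=2}^n(\sR_F)_{1j}\Phi$. We expand the squared norm of this vector and apply \eqref{eq:B1} to the off-diagonal terms.
\end{proof}

Finally, left multiplication by $\Op(e^{i(q\cdot x+y\cdot\xi)})$ is the operator $e^{i(q\cdot x+y\cdot\xi)}e^{i\hbar(q\cdot\eta+y\cdot k)/2}$ on $\hh$. Let $|\phi|_n=\iint\jb{(q,y)}^n|\widehat\phi(q,y)|\dd q\dd y$. By superposition,
\begin{equation}\label{eq:B3}
\n{\Op(\phi)^l\chi}_n\lesssim|\phi|_n\n\chi_n,\qquad\n{\Op(\phi)^l\chi-\phi\chi}_n\lesssim\hbar\,|\phi|_{n+1}\n\chi_{n+1}.
\end{equation}

\end{document}
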